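\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\uno}{\mathbf{1}}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Cc}{\mathbb C}
\newcommand{\toto}{\longrightarrow}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Irr}{\operatorname{Irr}}
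\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\FPdim}{\operatorname{FPdim}}
\newcommand{\vect}{\operatorname{Vec}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Nm}{\operatorname{N}}

\begin{document}

\title[Tensor functors of bounded index]{Tensor functors of bounded index
between fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a dominant tensor functor of index $n$ between fusion categories
is controlled by a fusion subcategory whose dimension is bounded in terms of
$n$ alone, and divides $n!$ if $n$ is an integer. We also show that the indices
of dominant tensor functors and of fusion subcategories form a discrete set of
real numbers. Both results come from a finiteness theorem: only finitely many
braided fusion categories are generated by a connected \'etale algebra of
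bounded dimension. No normality, integrality, pivotality or unitarity is
assumed. As applications, a Hopf subalgebra of index $n$ of a semisimple Hopf
algebra contains a normal coideal subalgebra of index dividing $n!$, and there
are finitely many semisimple Yetter--Drinfeld Hopf algebras of each dimension,
over all semisimple Hopf algebras together.
\end{abstract}

\maketitle

\section{Introduction}

A basic strategy in the classification of tensor categories is to recover a
category $\C$ from a quotient, that is, from a dominant tensor functor
$F:\C\to\D$, together with some additional data. For fusion categories, the
difference in size between $\C$ and $\D$ is measured by the \emph{index}
$$n=\FPdim\C/\FPdim\D .$$

The strategy works well when $F$ is normal in the sense of Brugui\`eres and
Natale \cite{BN1}. Then $F$ belongs to an exact sequence, and the kernel of $F$
is a fusion category of dimension $n$, however large $\C$ may be. This is the
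case for equivariantizations, and for the exact sequences
$$\Rep G\toto\D^{(G,\Gamma)}\toto\D$$
that Natale attached to crossed actions of matched pairs of groups \cite{N1}.
Exact sequences are related by duality to exact factorizations \cite{Ge}, and
much is now known about both; see \cite{N2}, \cite{MPP}, \cite{ENO2}.

Most dominant functors are not normal. The model is the restriction functor
$\Rep G\to\Rep K$, where $K$ is an arbitrary subgroup of index $n$ of a finite
group $G$. In that case the kernel is replaced by the permutation group induced
by $G$ on $G/K$. Its order divides $n!$, because it embeds in the symmetric
group. This is Poincar\'e's theorem on the core of a subgroup, and also the
usual bound for the degree of a Galois closure.

\medbreak Our purpose is to establish this principle for all fusion categories.
Here there is no set of cosets to permute, and $n$ need not be rational.

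The object of $\C$ that plays the role of $G/K$ is $A=I(\uno)$, where $I$ is the
right adjoint of $F$. It is an algebra of dimension $n$, and $\D$ is the category
of $A$-modules in $\C$. Let $\C_F$ be the fusion subcategory generated by $A$. We
call it the \emph{Galois category} of $F$. It is the kernel of $F$ when $F$ is
normal. We prove the following in Theorem \ref{functors}.
\begin{itemize}
\item If $n$ is an integer, then $\C_F$ is integral and $\FPdim\C_F$ divides $n!$.
For arbitrary $n$, it divides an explicit algebraic integer $P(n)$.
\item For each real number $N$, only finitely many numbers $n\le N$ occur as
indices, and only finitely many fusion categories occur as Galois categories of
functors of index at most $N$.
\end{itemize}
The same holds in the dual situation: the indices of fusion subcategories form a
discrete set, and a fusion subcategory of index $n$ has a core of index dividing
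$P(n)$. See Theorem \ref{subcategories}.

Discreteness is in contrast with the behaviour of the Jones index, whose values
$4\cos^2(\pi/h)$ accumulate at $4$ already among subfactors of finite depth. The
reason for the difference is that $A$ is a \emph{commutative} algebra in the
Drinfeld center of $\C$. Our main results, Theorems \ref{factorial} and
\ref{finiteness}, are accordingly statements about connected \'etale algebras in
arbitrary braided fusion categories.

\medbreak These results have consequences for semisimple Hopf algebras. A Hopf
subalgebra of index $n$ contains a normal left coideal subalgebra whose index
divides $n!$ (Theorem \ref{hopf-core}). The automorphism group of a semisimple
Hopf algebra of dimension $n$, which is finite by a theorem of Radford \cite{Ra},
has order dividing $(n-1)!$ (Corollary \ref{automorphisms}). The finiteness
theorem of \c{S}tefan \cite{St} extends to Yetter--Drinfeld Hopf algebras,
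uniformly in the base Hopf algebra (Theorem \ref{yetter-drinfeld}).

\medbreak The earlier results closest to ours concern the smallest indices.
Kobayashi and Masuoka \cite{KM}, and then Brugui\`eres and Natale \cite{BN1},
\cite{BN2}, proved normality when the index is $2$ or the least prime divisor of
the dimension. Carpi, Kawahigashi and Longo \cite{CKL} determined the first index
values of conformal subnets, by means of the classification of subfactors of
small index. Cores of Hopf subalgebras were studied by Burciu \cite{Bu}, and the
tensor powers of the module $A$ by Kadison \cite{Ka}.

\medbreak The main tool in our proof is the Galois symmetry of modular categories
\cite{dBG}, \cite{CG}. We use it to show that every eigenvalue of $A$ in the
Grothendieck ring lies in the field $\Qq(n)$, and that every conjugate of $n$
other than $n$ lies in the interval $[1,n-1]$. This is Theorem \ref{galois}. The
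first fact allows us to apply an argument that Blichfeldt \cite{Bl} devised for
group characters. The second, combined with a theorem of Loxton \cite{Lo}, gives
discreteness. Cyclotomic integers with small conjugates were used before to
restrict dimensions in fusion categories by Calegari, Morrison and Snyder
\cite{CMS}.

\medbreak We work over the field $\Cc$. The bound $P(n)$ is explicit, but our
proof of discreteness gives no explicit count of the indices below $N$.
Semisimplicity cannot be dropped, see Subsection \ref{nonsemisimple}.

\medbreak Section \ref{prels} collects the known results that we use. In Section
\ref{sec-galois} we study the Galois conjugates of an \'etale algebra, and in
Section \ref{sec-main} we prove the main theorems. Section \ref{sec-conseq}
applies them to tensor functors, Hopf monads and fusion subcategories, and
Section \ref{sec-hopf} to Hopf algebras. In Section \ref{sec-examples} we find
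all indices up to $5$ and give examples showing that the statements are sharp.

\section{Preliminaries}\label{prels}

\subsection{Fusion categories}\label{fusion}
Our general references are \cite{ENO} and \cite{EGNO}. Let $\C$ be a fusion
category. We write $\Irr(\C)$ for the set of its simple objects up to
isomorphism, $\Gr(\C)$ for its Grothendieck ring, $\Z(\C)$ for its Drinfeld
center, and $\gen X$ for the fusion subcategory generated by an object $X$. The
\emph{eigenvalues} of $X$ are those of left multiplication by $[X]$ on
$\Gr(\C)$, that is, the roots of the minimal polynomial of $[X]$.

Frobenius--Perron dimensions are real cyclotomic integers
\cite[Corollary 8.54]{ENO}. Divisibility among them always refers to the ring of
algebraic integers. The dimension of a fusion subcategory of $\C$, and that of
the image of $\C$ under a tensor functor, both divide $\FPdim\C$
\cite[Section 8]{ENO}. By the \emph{image} of a tensor functor we mean the fusion
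subcategory generated by its values.

We shall use Ocneanu rigidity in the following form
\cite[Section 9.1]{EGNO}. Up to equivalence, there are finitely many fusion
categories of bounded Frobenius--Perron dimension, finitely many tensor functors
between two given fusion categories, and finitely many indecomposable semisimple
module categories over a given one. In particular, a fusion category has finitely
many braidings and finitely many connected separable algebras.

\subsection{\'Etale algebras}\label{etale}
Let $\B$ be a braided fusion category. An algebra $A$ in $\B$ is \emph{\'etale}
if it is commutative and separable, and \emph{connected} if
$\dim\Hom(\uno,A)=1$. We recall some facts from \cite[Section 3]{DMNO}.

Let $A$ be a connected \'etale algebra with multiplication $m$, and let
$\epsilon:A\to\uno$ be the retraction of the unit. Then the pairing $\epsilon m$
is nondegenerate, so that $A$ is self-dual. The category $\B_A$ of $A$-modules is
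a fusion category, and the free module functor $X\mapsto A\otimes X$ is a
dominant tensor functor of index $\FPdim A$. For every $A$-module $M$ we have
\begin{equation}\label{reciprocity}
\Hom_A(A\otimes X,M)\cong\Hom(X,M).
\end{equation}
An $A$-module is \emph{local} if its action is unchanged when composed with the
double braiding.

Conversely, let $\B\to\D$ be a central tensor functor to a fusion category, with
right adjoint $I$. Then $I(\uno)$ is a connected \'etale algebra in $\B$
\cite[Lemma 3.5]{DMNO}.

If $F:\C\to\D$ is any dominant tensor functor between fusion categories, with
right adjoint $I$, then $A=I(\uno)$ has a half-braiding which makes it a connected
\'etale algebra in $\Z(\C)$. The functor $F$ identifies with the free module
functor $\C\to\C_A$, and its index is $\FPdim A$. It is \emph{normal} if and only
if $F(A)$ is a multiple of $\uno$. See \cite[Proposition 3.5, Sections 4 and
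6]{BN1}.

\begin{lemma}\label{positive}
Let $A$ be a connected \'etale algebra in $\B$, with $\FPdim A=n$. Then
multiplication by $[A]$ is given by a symmetric matrix in the basis $\Irr(\B)$.
Every eigenvalue of $A$ is an algebraic integer all of whose conjugates lie in
$[0,n]$.
\end{lemma}

\begin{proof}
By \eqref{reciprocity}, the multiplicity of $Y$ in $A\otimes X$ is
$\dim\Hom_A(A\otimes Y,A\otimes X)$. Thus the matrix is a Gram matrix with integer
entries. Its spectral radius is $n$.
\end{proof}

\subsection{Modular categories}\label{modular}
Let $\M$ be a modular category with twist $\theta$, and let $s$ be its
$S$-matrix divided by a square root of its global dimension. The matrix $s$ is
symmetric and invertible, the entries $s_{\uno,W}$ are nonzero, and the
characters of $\Gr(\M)$ are exactly the maps
$$\chi_W(X)=s_{X,W}/s_{\uno,W},\qquad W\in\Irr(\M).$$
One of them is $\FPdim$.

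For every $\sigma\in\Gal(\overline\Qq/\Qq)$ there are a permutation $\hat\sigma$
of $\Irr(\M)$ and signs $\varepsilon_\sigma(X)$ such that
\begin{equation}\label{symmetry}
\sigma(s_{X,W})=\varepsilon_\sigma(X)\,s_{\hat\sigma(X),W},\qquad X,W\in\Irr(\M).
\end{equation}
See \cite{dBG}, \cite{CG}, \cite[Appendix]{ENO}.

\medbreak Let $A$ be a connected \'etale algebra in $\M$ such that $\theta_A=\id$.
Its categorical dimension is not zero. Indeed, let $\gamma$ be the copairing dual
to $\epsilon m$. Since $A$ is commutative and $\theta_A=\id$, that dimension
equals $\epsilon m\gamma$, which is nonzero by separability. So $A$ is a rigid
algebra in the sense of Kirillov and Ostrik \cite{KO}.

For $X\in\Irr(\M)$ and a simple local module $M$, put $b_{X,M}=\dim\Hom(X,M)$. By
\cite[Theorems 4.1 and 4.5]{KO}, the local modules form a modular category, and
$sb=bs^0$, where $s^0$ is a scalar multiple of its $S$-matrix. Since $s$ and
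$s^0$ are symmetric, the integer matrix $Z=bb^{t}$ satisfies
\begin{equation}\label{invariance}
Zs=sZ.
\end{equation}
For $Y\in\Irr(\M)$, let $\ell(Y)$ be the largest local submodule of
$A\otimes Y$. By \eqref{reciprocity},
\begin{equation}\label{localpart}
[\ell(Y)]=\sum_{X}Z_{Y,X}[X]\quad\text{in }\Gr(\M),\qquad \ell(\uno)=A.
\end{equation}

\subsection{Cyclotomic integers}
We shall need the following theorem of Loxton.

\begin{theorem}[\cite{Lo}]\label{loxton}
For every $N>0$ there is an integer $L$ such that every cyclotomic integer whose
conjugates all have absolute value at most $N$ is a sum of at most $L$ roots of
unity.
\end{theorem}

\section{Galois conjugates of an \'etale algebra}\label{sec-galois}

\subsection{The modular case}
The following identity expresses the conjugates of all the eigenvalues of $A$ at
once, in terms of the local part of a single free module.

\begin{proposition}\label{identity}
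Let $A$ be a connected \'etale algebra in a modular category $\M$, with
$\theta_A=\id$. Let $\sigma\in\Gal(\overline\Qq/\Qq)$ and $Y=\hat\sigma(\uno)$.
Then, for every character $\chi$ of $\Gr(\M)$, we have $\chi(Y)\neq0$ and
\begin{equation}\label{key}
\sigma(\chi(A))=\frac{\chi(\ell(Y))}{\chi(Y)}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{symmetry}, $\sigma(s)=G s$, where $G$ is the signed permutation matrix
with entries $G_{X,\hat\sigma(X)}=\varepsilon_\sigma(X)$. The matrix $Z$ is
rational, so \eqref{invariance} implies that it commutes with $\sigma(s)$. Hence
it commutes with $G=\sigma(s)s^{-1}$, and $\sigma(Zs)=G\,Zs$. Reading off the row
indexed by $\uno$, we find
$$\sigma\big((Zs)_{\uno,W}\big)=\varepsilon_\sigma(\uno)\,(Zs)_{Y,W},\qquad
\sigma(s_{\uno,W})=\varepsilon_\sigma(\uno)\,s_{Y,W}.$$
The second equality shows that $\chi_W(Y)\neq0$. By \eqref{localpart}, we have
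$(Zs)_{X,W}=\chi_W(\ell(X))\,s_{\uno,W}$ for all $X$. Dividing the first equality
by the second gives \eqref{key} for $\chi=\chi_W$.
\end{proof}

\subsection{Reduction to the modular case}
We have not assumed that $\B$ is spherical, and even if it is, $\theta_A$ need not
be the identity. The next lemma removes both difficulties.

\begin{lemma}\label{reduction}
Let $A$ be a connected \'etale algebra in a braided fusion category $\B$. There
exist a modular category $\M$ and a connected \'etale algebra $\hat A$ in $\M$
such that:
\begin{enumerate}
\item[(i)] $\theta_{\hat A}=\id$ and $\FPdim\hat A=2\FPdim A$.
\item[(ii)] If $t$ is an eigenvalue of $A$, then $2t$ is an eigenvalue of $\hat A$.
\item[(iii)] $\hat A$ contains an invertible object $g\ncong\uno$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde\B$ be the sphericalization of $\B$
\cite[Remark 3.1, Proposition 5.14]{ENO}. It is the equivariantization of $\B$
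under an action of $\Zz_2$ by the double dual functor. This functor is braided,
so $\tilde\B$ is a spherical braided fusion category and the forgetful functor
$U:\tilde\B\to\B$ is braided. Let $J$ be its right adjoint.

The composite $\tilde\B\to\B\to\B_A$ is central. Therefore $\tilde A=J(A)$ is a
connected \'etale algebra in $\tilde\B$. We have
$U(\tilde A)\cong A\oplus A^{**}\cong A\oplus A$. Moreover $\tilde A$ contains
$J(\uno)$, which is the sum of $\uno$ and a nontrivial invertible object. We
regard $\tilde A$ as an algebra in the modular category $\Z(\tilde\B)$, by means
of the braiding.

Since $\tilde A$ is commutative, $\theta_{\tilde A}$ is an algebra automorphism,
and so it preserves the nondegenerate pairing $\epsilon m$. Hence
$\theta_X^2=\theta_X\theta_{X^*}=1$ for every simple $X\subseteq\tilde A$. The
eigenspaces of $\theta_{\tilde A}$ thus define a $\Zz_2$-grading of algebras
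$\tilde A=\tilde A_+\oplus\tilde A_-$.

Let $\T=\Z(\vect_{\Zz_2})$, and let $e$ be the nontrivial simple object of its
Tannakian subcategory $\Rep\Zz_2$. Endow $\T$ with a spherical structure in which
$e$ has dimension $-1$. Then $\T$ is modular and $\theta_e=-1$. Put
$$\M=\Z(\tilde\B)\boxtimes\T,\qquad
\hat A=(\tilde A_+\boxtimes\uno)\oplus(\tilde A_-\boxtimes e).$$
The associator and braiding of $\gen e$ are trivial, so $\hat A$ is a connected
commutative algebra. It is separable, because the even component of a
separability idempotent of $\tilde A$ is again one.

Properties (i) and (iii) are now clear. A polynomial that annihilates $[\hat A]$
annihilates $[\tilde A]$, as we see by applying $\FPdim$ to the factor $\Gr(\T)$.
It therefore annihilates $[U(\tilde A)]=2[A]$. This gives (ii).
\end{proof}

\begin{theorem}\label{galois}
Let $A$ be a connected \'etale algebra in a braided fusion category, and let
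$n=\FPdim A$. Then:
\begin{enumerate}
\item[(i)] Every eigenvalue of $A$ belongs to $\Qq(n)$.
\item[(ii)] Every conjugate of $n$ other than $n$ belongs to the interval
$[1,n-1]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\M$, $\hat A$ and $g$ as in Lemma \ref{reduction}. Let
$\sigma\in\Gal(\overline\Qq/\Qq)$ and $Y=\hat\sigma(\uno)\in\Irr(\M)$.

We claim that every nonzero direct summand $M$ of the module $\hat A\otimes Y$
satisfies
\begin{equation}\label{lower}
\FPdim M\ge2\FPdim Y.
\end{equation}
By \eqref{reciprocity}, $M$ contains $Y$. Since $\epsilon m$ is nondegenerate and
$\hat A$ is connected, there is a copy of $g^*$ in $\hat A$ such that
multiplication $g^*\otimes g\to\hat A$ is a nonzero multiple of the unit. Hence
the action $g\otimes M\to M$ is a monomorphism, and $M$ also contains
$g\otimes Y$. No character of $\Gr(\M)$ vanishes on $Y$, by Proposition
\ref{identity}. So $[Y]$ is not a zero divisor, and $g\otimes Y\ncong Y$. This
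proves \eqref{lower}.

Write $\hat A\otimes Y=\ell(Y)\oplus M'$ as $\hat A$-modules. Applying \eqref{key}
to $\chi=\FPdim$, we get
\begin{equation}\label{fpkey}
2\sigma(n)=\frac{\FPdim\ell(Y)}{\FPdim Y}=2n-\frac{\FPdim M'}{\FPdim Y}.
\end{equation}
In particular $\ell(Y)\neq0$. If $\sigma(n)\neq n$, then $M'\neq0$ as well, and
\eqref{lower} gives $2\le2\sigma(n)\le2n-2$. This proves (ii).

Suppose that $\sigma(n)=n$. Then $M'=0$ by \eqref{fpkey}, that is,
$\ell(Y)=\hat A\otimes Y$. Now \eqref{key} says that
$\sigma(\chi(\hat A))=\chi(\hat A)$ for \emph{every} character $\chi$. Thus each
$\sigma$ that fixes $n$ fixes all the eigenvalues of $\hat A$, and hence those of
$A$, by Lemma \ref{reduction} (ii). This proves (i).
\end{proof}

\section{The category $\gen A$}\label{sec-main}

\subsection{Divisibility}
Let $\I$ be the set of Frobenius--Perron dimensions of connected \'etale algebras
in braided fusion categories.

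\begin{definition}
For $n\in\I$, let $\Sigma(n)$ be the set of algebraic integers $t\in\Qq(n)$,
$t\neq n$, all of whose conjugates lie in $[0,n]$. This set is finite. We put
$$P(n)=\prod_{t\in\Sigma(n)}(n-t).$$
\end{definition}

If $n$ is an integer, then $\Sigma(n)=\{0,\dots,n-1\}$ and $P(n)=n!$.

\begin{theorem}\label{factorial}
Let $A$ be a connected \'etale algebra in a braided fusion category, and let
$n=\FPdim A$. Then $\FPdim X\in\Qq(n)$ for all $X\in\gen A$. The number
$\FPdim\gen A$ divides $P(n)$, and
$$\FPdim\gen A\le\big|\Nm_{\Qq(n)/\Qq}P(n)\big|.$$
If $n$ is an integer, then $\gen A$ is an integral fusion category whose dimension
divides $n!$, and each of its simple objects occurs in $A^{\otimes n}$.
\end{theorem}

\begin{proof}
Let $t_1,\dots,t_k$ be the distinct eigenvalues of $A$ other than $n$. They
belong to $\Sigma(n)$, by Lemma \ref{positive} and Theorem \ref{galois} (i).
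Following Blichfeldt, consider the element
$$q=\prod_{i=1}^k([A]-t_i)\in\Gr(\gen A)\otimes\Cc.$$
Multiplication by $[A]$ is diagonalizable, so $[A]\,q=nq$.

Since $A$ is self-dual, each simple object of $\gen A$ occurs in a power of $A$.
The symmetric matrix of $[A]$ on $\Gr(\gen A)$ is therefore irreducible. By the
Frobenius--Perron theorem, its eigenspace for the eigenvalue $n$ is spanned by the
regular element. Thus
\begin{equation}\label{regular}
q=c\sum_{X\in\Irr(\gen A)}\FPdim(X)\,[X]
\end{equation}
for some scalar $c$. Applying $\FPdim$, we obtain
\begin{equation}\label{product}
\prod_{i=1}^k(n-t_i)=c\,\FPdim\gen A,
\end{equation}
so that $c\neq0$.

The coefficients of $q$ are algebraic integers of $\Qq(n)$, and $c$ is the
coefficient of $[\uno]$. Hence \eqref{regular} shows that $\FPdim X\in\Qq(n)$, and
\eqref{product} shows that $\FPdim\gen A$ divides $P(n)$. Each conjugate
$\sum_X\sigma(\FPdim X)^2$ of $\FPdim\gen A$ is at least $1$. So $\FPdim\gen A$ is
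at most its norm, which divides the norm of $P(n)$.

If $n$ is an integer, then $k\le n$. By \eqref{regular}, every simple object of
$\gen A$ occurs in $A^{\otimes j}$ for some $j\le k$. It then occurs in
$A^{\otimes n}$, because $A$ contains $\uno$.
\end{proof}

\subsection{Finiteness}
The bound in Theorem \ref{factorial} depends on the degree of $n$, and not only on
its size. We control the degree by means of the gap in Theorem \ref{galois} (ii).

\begin{lemma}\label{isolated}
For every $N>0$ there are only finitely many cyclotomic integers $x$ such that
each conjugate $x'$ of $x$ satisfies $|x'|\le N$, and either $x'=x$ or
$|x'-x|\ge1$.
\end{lemma}

The proof uses the equidistribution of Galois orbits of torsion points in a torus.
This is well known, see \cite{Bi}, but we include the argument.

\begin{proof}
Suppose that $x_1,x_2,\dots$ are distinct numbers of this kind. By Theorem
\ref{loxton}, after passing to a subsequence we may write $x_j=p(z_j)$, where $z_j$
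is a point of finite order of a fixed torus $U(1)^L$ and $p$ is the sum of the
coordinates.

For $a\in\Zz^L$, denote by $z\mapsto z^a$ the corresponding character. By a
diagonal argument we may assume that $z_j$ converges to a point $w$, and that for
each $a$ either $z_j^a$ is eventually constant or its order tends to infinity.
The elements $a$ of the first kind form a subgroup $\Lambda$, and $\Zz^L/\Lambda$
is torsion-free. Hence
$$V=\{z\in U(1)^L\mid z^a=w^a\text{ for all }a\in\Lambda\}$$
is a coset of a connected closed subgroup. Since $\Lambda$ is finitely generated,
we may assume that $z_j\in V$ for all $j$, and we may choose $r$ such that all the
numbers $w^a$, $a\in\Lambda$, are $r$-th roots of unity.

Let $\mu_j$ be the uniform probability measure on the orbit of $z_j$ under
$\Gal(\overline\Qq/\Qq(\zeta_r))$. It is supported on $V$. For a root of unity
$\zeta$, the trace of $\zeta$ from $\Qq(\zeta_r,\zeta)$ to $\Qq(\zeta_r)$ is zero
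or a root of unity, as one checks one prime at a time. Therefore, for
$a\notin\Lambda$,
$$\Big|\int z^a\,d\mu_j\Big|\le\frac1{[\Qq(\zeta_r,z_j^a):\Qq(\zeta_r)]}\toto0.$$
For $a\in\Lambda$ the integral equals $w^a$. So $\mu_j$ converges weakly to the
invariant probability measure on $V$. In particular, every point of $V$ is a limit
of conjugates $z_j'$ of the points $z_j$.

The function $p$ is not constant on $V$, because the $x_j$ are distinct. As $V$ is
connected, there is $v\in V$ with $0<|p(v)-p(w)|<1$. Choose conjugates $z_j'\to v$.
For large $j$, the conjugate $p(z_j')$ of $x_j$ satisfies $0<|p(z_j')-x_j|<1$. This
is a contradiction.
\end{proof}

\begin{theorem}\label{finiteness}
Let $N$ be a real number.
\begin{enumerate}
\item[(i)] The set $\I\cap[1,N]$ is finite.
\item[(ii)] Up to equivalence, there are finitely many pairs $(\B,A)$, where $\B$
is a braided fusion category and $A$ is a connected \'etale algebra such that
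$\B=\gen A$ and $\FPdim A\le N$.
\end{enumerate}
\end{theorem}

\begin{proof}
The elements of $\I\cap[1,N]$ are cyclotomic integers. They satisfy the hypothesis
of Lemma \ref{isolated}, by Theorem \ref{galois} (ii). This gives (i). By (i) and
Theorem \ref{factorial}, the categories in (ii) have bounded dimension. Part (ii)
then follows from Ocneanu rigidity, as recalled in Subsection \ref{fusion}.
\end{proof}

\section{Main consequences}\label{sec-conseq}

\subsection{Dominant tensor functors}
Let $F:\C\to\D$ be a dominant tensor functor between fusion categories, with right
adjoint $I$, and let $A=I(\uno)$.

\begin{definition}
The \emph{Galois category} of $F$ is the fusion subcategory $\C_F$ of $\C$
generated by $A$. We denote its image by $\D_F=\gen{F(A)}$.
\end{definition}

Since $A$ belongs to $\C_F$, the restricted functor $\C_F\to\D_F$ has the same
algebra as $F$. So it has the same index $n$, and
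\begin{equation}\label{sameindex}
\FPdim\C_F=n\,\FPdim\D_F.
\end{equation}
The functor $F$ is normal exactly when $\D_F=\vect$. In that case
$\C_F\to\C\to\D$ is an exact sequence. For instance, the Galois category of the
forgetful functor $\D^{(G,\Gamma)}\to\D$ of a crossed action is $\Rep G$.

\begin{theorem}\label{functors}
Let $F:\C\to\D$ be a dominant tensor functor of index $n$ between fusion
categories.
\begin{enumerate}
\item[(i)] We have $n\in\I$, and $\FPdim\C_F$ divides $P(n)$.
\item[(ii)] If $n$ is an integer, then $\C_F$ and $\D_F$ are integral, and their
dimensions divide $n!$ and $(n-1)!$, respectively.
\item[(iii)] As $F$ ranges over all such functors of index at most $N$, there are
finitely many possibilities for $n$, and finitely many for the functor
$\C_F\to\D_F$ up to equivalence.
\end{enumerate}
\end{theorem}

\begin{proof}
The algebra $A$ is connected and \'etale in $\Z(\C)$, and has dimension $n$. Let
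$\E$ be the fusion subcategory of $\Z(\C)$ that it generates. Then $\C_F$ is the
image of $\E$ under the forgetful functor. So $\FPdim\C_F$ divides $\FPdim\E$ and
does not exceed it. Parts (i) and (iii) follow from Theorems \ref{factorial} and
\ref{finiteness} and Ocneanu rigidity.

If an object of a fusion category has integer dimension, then so do its simple
summands $X$. Indeed, the sum of their dimensions is fixed by every $\sigma$, while
$\sigma(\FPdim X)\le\FPdim X$. Applying this to the powers of $A$ and $F(A)$, and
using \eqref{sameindex}, we get (ii).
\end{proof}

\begin{corollary}
Let $N>1$. Among the fusion categories without nontrivial proper fusion
subcategories, only finitely many admit a dominant tensor functor of index $n$ with
$1<n\le N$.
\end{corollary}

\begin{proof}
For such a category and such a functor we have $\C=\C_F$.
\end{proof}

The following criterion contains the normality statements of \cite{KM},
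\cite{BN1} and \cite{BN2} for index $2$ and for the least prime index.

\begin{corollary}
Let $F:\C\to\D$ be a dominant tensor functor between fusion categories whose index
$n$ is an integer. If $(n-1)!$ is coprime to $\FPdim\D$, then $F$ is normal.
\end{corollary}

\begin{proof}
The integer $\FPdim\D_F$ divides both numbers, so $\D_F=\vect$.
\end{proof}

\subsection{Hopf monads}
The crossed extensions of \cite{N1} are constructed from Hopf monads $T$ such that
$T(\uno)$ is a trivial object. The next result limits how far $T(\uno)$ can be from
trivial in general.

\begin{corollary}\label{monads}
Let $T$ be a faithful linear Hopf monad on a fusion category $\D$, such that $\D^T$
is a fusion category. Then $n=\FPdim T(\uno)$ belongs to $\I$, and
$\FPdim\gen{T(\uno)}$ divides $P(n)/n$. If $n$ is an integer, it divides $(n-1)!$.
\end{corollary}

\begin{proof}
The forgetful functor $F:\D^T\to\D$ is dominant, since $T$ is faithful. Its left
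and right adjoints agree on objects, by semisimplicity. Hence $F(A)\cong T(\uno)$,
and we apply Theorem \ref{functors} and \eqref{sameindex}.
\end{proof}

\subsection{Fusion subcategories}
The \emph{index} of a fusion subcategory $\D\subseteq\C$ is
$\FPdim\C/\FPdim\D$. Note that a subcategory $\vect_K\subseteq\vect_G$ is the image
of a fusion subcategory of $\Z(\vect_G)$ exactly when the subgroup $K$ is normal.
Thus the following theorem extends Poincar\'e's theorem.

\begin{theorem}\label{subcategories}
Let $\D$ be a fusion subcategory of index $n$ of a fusion category $\C$. Then
$n\in\I$. Moreover, $\D$ contains a fusion subcategory which is the image of a
fusion subcategory of $\Z(\C)$, and whose index in $\C$ divides $P(n)$ and is at
most $|\Nm_{\Qq(n)/\Qq}P(n)|$.
\end{theorem}

\begin{proof}
Let $U:\Z(\C)\to\C$ be the forgetful functor and $L$ its \'etale algebra, so that
$\C=\Z(\C)_L$. By \cite[Theorem 4.10]{DMNO}, there is an inclusion-reversing
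bijection $B\mapsto\C(B)$ from the \'etale subalgebras of $L$ to the fusion
subcategories of $\C$, and $\C(B)$ has index $\FPdim B$. Here $\C(B)$ is the image
of the category of local $B$-modules under $L\otimes_B-$. In particular, if
$Y\in\Z(\C)$ centralizes $B$, then $B\otimes Y$ is local and $U(Y)\in\C(B)$.

Write $\D=\C(A)$. Then $n=\FPdim A\in\I$. Let $\E=\gen A\subseteq\Z(\C)$, and let
$\E'$ be its centralizer. By \cite[Theorem 3.14]{DGNO},
\begin{equation}\label{centralizer}
\FPdim\E\,\FPdim\E'=(\FPdim\C)^2.
\end{equation}
Let $B$ and $B'$ be the largest subobjects of $L$ lying in $\E$ and $\E'$. They are
the \'etale algebras of the restrictions of $U$ to $\E$ and $\E'$. Denote the images
of these restrictions by $U(\E)$ and $U(\E')$. We have $U(\E')\subseteq\C(B)$ and
$U(\E)\subseteq\C(B')$. Taking dimensions,
$$\frac{\FPdim\E'}{\FPdim B'}\le\frac{\FPdim\C}{\FPdim B},\qquad
\frac{\FPdim\E}{\FPdim B}\le\frac{\FPdim\C}{\FPdim B'}.$$
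By \eqref{centralizer}, both inequalities are equalities. Hence $U(\E')=\C(B)$. This
category is contained in $\D$, because $A\subseteq B$. Its index is
$\FPdim B=\FPdim\E/\FPdim U(\E)$, and we conclude by Theorem \ref{factorial}.
\end{proof}

\section{Semisimple Hopf algebras}\label{sec-hopf}

We refer to \cite{Mo} for the general facts on Hopf algebras used in this section.
Let $K$ be a Hopf subalgebra of a semisimple Hopf algebra $H$, and let
$Q=H/HK^+$ be the module induced from the trivial representation of $K$. Let
$\pi:H\to\overline H$ be the quotient by the largest Hopf ideal that annihilates
$Q$, so that $\Rep\overline H=\gen Q$.

\begin{theorem}\label{hopf-core}
Suppose that $\dim H=n\dim K$. Then $\dim\overline H$ divides $n!$. The
coinvariants $H^{\operatorname{co}\pi}$ form a normal left coideal subalgebra of $H$
which is contained in $K$, and whose index in $H$ divides $n!$.
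\end{theorem}

\begin{proof}
The restriction functor $\Rep H\to\Rep K$ is dominant of index $n$, and its algebra
is isomorphic to $Q$ as an $H$-module. So its Galois category is $\Rep\overline H$,
and the first claim follows from Theorem \ref{functors}.

The coinvariants of a surjective Hopf algebra map form a normal left coideal
subalgebra, and $\dim H=\dim H^{\operatorname{co}\pi}\dim\overline H$. Suppose that
$h_{(1)}\otimes\pi(h_{(2)})=h\otimes1$. Letting the second factor act on the class
of $1$ in $Q$, we see that $h$ is coinvariant for the map $H\to H/HK^+$. Since $H$
is free over $K$, this means that $h\in K$.
\end{proof}

\begin{corollary}\label{automorphisms}
Let $H$ be a semisimple Hopf algebra of dimension $n$. Then the order of its group
of Hopf algebra automorphisms divides $(n-1)!$.
\end{corollary}

\begin{proof}
This group $G$ is finite \cite{Ra}. Apply Theorem \ref{hopf-core} to the inclusion
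$\Cc G\subseteq H\rtimes G$, which has index $n$. The module $Q$ is $H$, with $G$
acting by automorphisms. The coinvariants of $\pi$ form a coideal subalgebra of
$\Cc G$, so they are spanned by elements $g\in G$ with $\pi(g)=1$. Such an element
acts trivially on $Q$, whence $g=1$. Thus $\pi$ is an isomorphism, and $n|G|$
divides $n!$.
\end{proof}

Yetter--Drinfeld Hopf algebras over different Hopf algebras may be compared as
\emph{braided Hopf algebras}. An isomorphism is then a linear bijection that
preserves the product, the coproduct and the braiding.

\begin{theorem}\label{yetter-drinfeld}
Let $K$ be a semisimple Hopf algebra, and let $R$ be a semisimple Yetter--Drinfeld
Hopf algebra over $K$ of dimension $n$. Then $R$, with its braiding, is a Hopf algebra
in $\Rep K'$ for a semisimple quasitriangular Hopf algebra $K'$ whose dimension
divides $(n-1)!$. For fixed $n$ and varying $K$, there are finitely many such $R$ up
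to isomorphism of braided Hopf algebras.
\end{theorem}

\begin{proof}
Regard $R$ as a Hopf algebra in the braided fusion category $\Rep D(K)$. Then
$T=R\otimes-$ is a faithful Hopf monad. Its modules are the representations of the
smash product $R\#D(K)$, which is semisimple because $R$ and $D(K)$ are. By Corollary
\ref{monads}, $\FPdim\gen R$ divides $(n-1)!$. We have $\gen R=\Rep K'$ for a
quotient Hopf algebra $K'$ of $D(K)$. This proves the first claim.

The bosonization $R\#K'$ is a semisimple Hopf algebra whose dimension divides $n!$.
There are finitely many of these \cite{St}. Each has finitely many Hopf algebra
endomorphisms, since it has finitely many Hopf subalgebras and quotients, and these
have finite automorphism groups. Finally, $R$ is determined as a braided Hopf algebra
by $R\#K'$ together with its projection onto $K'$.
\end{proof}

\section{Some examples}\label{sec-examples}

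\subsection{The smallest indices}
Every positive integer belongs to $\I$. So does $(5+\sqrt5)/2$, which is the index
of $\vect$ in the Fibonacci category. So does $3+\sqrt3$, which is the dimension of
the \'etale algebra of type $E_6$ for $\mathfrak{sl}_2$ at level $10$ \cite{KO}. The
next proposition is the analogue, for arbitrary fusion categories, of the result of
\cite{CKL}. Its proof needs no classification of subfactors.

\begin{proposition}
We have $\I\cap[1,5]=\big\{1,\,2,\,3,\,\tfrac{5+\sqrt5}2,\,4,\,3+\sqrt3,\,5\big\}$.
\end{proposition}

\begin{proof}
Let $n\in\I$ be irrational with $n<5$, and let $n_1,\dots,n_d$ be its conjugates. They
lie in $[1,5)$, by Theorem \ref{galois}. By a theorem of Ostrik
\cite[Corollary 1.4]{Os}, the Frobenius--Perron dimension of a fusion category differs
from each of its conjugates by a unit factor. As $n$ is a quotient of two such
dimensions, the ratios $n_i/n_j$ are units. Therefore
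$$\Delta=\prod_{i<j}\frac{(n_i-n_j)^2}{n_in_j}$$
is a positive integer. Write $n_i=5^{x_i}$, with $0\le x_i<1$. The convexity of $\sinh$
gives
$$\frac{|n_i-n_j|}{\sqrt{n_in_j}}\le\frac4{\sqrt5}\,|x_i-x_j|.$$

The product of the six distances between four points of $[0,1]$ is at most
$\max_{0\le y\le1}y(1-y^2)^2/16=1/(25\sqrt5)$, and $(4/\sqrt5)^6<25\sqrt5$. If $d\ge4$,
multiplying over all sets of four conjugates gives $\Delta<1$, which is impossible.

Suppose that $d=3$. Then $\Delta^{1/2}\le(4/\sqrt5)^3/4<2$. The field $\Qq(n)$ is
cyclic, and $u=n_1/n_2$ satisfies $\Nm(u)=1$ and $|\Nm(u-1)|=\Delta^{1/2}$. Hence
$|\Nm(u-1)|=1$. After replacing $u$ by $u^{-1}$ if necessary, its characteristic
polynomial has the form $f=x^3-ax^2+(a+1)x-1$. Its roots are positive with product $1$,
so $a\ge3$. They all exceed $1/5$, so $f(1/5)=(20a-99)/125$ is negative, and $a\le4$.
But for $a=3$ and $a=4$ the discriminant of $f$ is $-31$ and $-23$, respectively. This
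contradicts the fact that the roots are real.

So $d=2$. Let $x^2-ax+b$ be the minimal polynomial of $n$. The integer
$a^2/b=2+n_1/n_2+n_2/n_1$ is $5$, $6$ or $7$. It is square-free, so it divides $a$. Since
$a<10$, we get $a=b\in\{5,6,7\}$. The value $7$ gives $n>5$, and the other two give the
numbers in the statement.
\end{proof}

\subsection{Sharpness of the bound}
The Galois category of the restriction functor $\Rep S_n\to\Rep S_{n-1}$ is $\Rep S_n$.
Thus $n!$ cannot be lowered in Theorems \ref{factorial}, \ref{functors} and
\ref{hopf-core}. The inclusion $\vect_{S_{n-1}}\subseteq\vect_{S_n}$ shows the same for
Theorem \ref{subcategories}.

\subsection{Simple Hopf algebras}
One might hope to replace the normal coideal subalgebra in Theorem \ref{hopf-core} by a
normal Hopf subalgebra of bounded index, and so obtain an exact sequence. This is not
possible.

Let $p$ be an odd prime and $G=S_3\times(\Zz_p\rtimes\Zz_2)$. Let $J$ be a nontrivial
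twist supported on the subgroup $\Zz_2\times\Zz_2$. Galindo and Natale \cite{GN} showed
that $(\Cc G)^J$ is a simple Hopf algebra. Its dimension is $12p$, and the subgroup
$\Zz_2\times(\Zz_p\rtimes\Zz_2)$ spans a Hopf subalgebra of index $3$.

\subsection{Non-semisimple Hopf algebras}\label{nonsemisimple}
Let $\zeta$ be a primitive root of unity of order $2r$. Let $H$ be the Hopf algebra of
dimension $4r$ generated by a group-like element $g$ and an element $x$, with
$$g^{2r}=1,\qquad gxg^{-1}=\zeta x,\qquad x^2=0,\qquad
\Delta(x)=x\otimes1+g^r\otimes x.$$
The Hopf subalgebra $K$ generated by $g$ has index $2$. The element $g$ acts on $H/HK^+$
with eigenvalues $1$ and $\zeta$. Hence $\dim\overline H\ge2r$, which is unbounded. So
Theorem \ref{functors} does not extend to arbitrary finite tensor categories, even in
index $2$.

\begin{thebibliography}{DMNO}

\bibitem[Bi]{Bi} Yu. Bilu, \emph{Limit distribution of small points on algebraic
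tori}, Duke Math. J. \textbf{89}, 465--476 (1997).

\bibitem[Bl]{Bl} H. F. Blichfeldt, \emph{A theorem concerning the invariants of linear
homogeneous groups, with some applications to substitution-groups}, Trans. Amer. Math.
Soc. \textbf{5}, 461--466 (1904).

\bibitem[BG]{dBG} J. de Boer, J. Goeree, \emph{Markov traces and $\mathrm{II}_1$ factors
in conformal field theory}, Commun. Math. Phys. \textbf{139}, 267--304 (1991).

\bibitem[BN1]{BN1} A. Brugui\`eres, S. Natale, \emph{Exact sequences of tensor
categories}, Int. Math. Res. Not. \textbf{2011} (24), 5644--5705 (2011).

\bibitem[BN2]{BN2} A. Brugui\`eres, S. Natale, \emph{Central exact sequences of tensor
categories, equivariantization and applications}, J. Math. Soc. Japan \textbf{66},
257--287 (2014).

\bibitem[Bu]{Bu} S. Burciu, \emph{Kernels of representations and coideal subalgebras of
Hopf algebras}, Glasgow Math. J. \textbf{54}, 107--119 (2012).

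\bibitem[CMS]{CMS} F. Calegari, S. Morrison, N. Snyder, \emph{Cyclotomic integers, fusion
categories, and subfactors}, Commun. Math. Phys. \textbf{303}, 845--896 (2011).

\bibitem[CKL]{CKL} S. Carpi, Y. Kawahigashi, R. Longo, \emph{On the Jones index values for
conformal subnets}, Lett. Math. Phys. \textbf{92}, 99--108 (2010).

\bibitem[CG]{CG} A. Coste, T. Gannon, \emph{Remarks on Galois symmetry in rational
conformal field theories}, Phys. Lett. B \textbf{323}, 316--321 (1994).

\bibitem[DMNO]{DMNO} A. Davydov, M. M\"uger, D. Nikshych, V. Ostrik, \emph{The Witt group of
non-degenerate braided fusion categories}, J. Reine Angew. Math. \textbf{677}, 135--177
(2013).

\bibitem[DGNO]{DGNO} V. Drinfeld, S. Gelaki, D. Nikshych, V. Ostrik, \emph{On braided fusion
categories I}, Selecta Math. \textbf{16}, 1--119 (2010).

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, \emph{Tensor categories},
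Math. Surveys Monogr. \textbf{205}, Amer. Math. Soc., Providence, RI, 2015.

\bibitem[ENO1]{ENO} P. Etingof, D. Nikshych, V. Ostrik, \emph{On fusion categories}, Ann.
Math. \textbf{162}, 581--642 (2005).

\bibitem[ENO2]{ENO2} P. Etingof, D. Nikshych, V. Ostrik, \emph{Twisted Deligne products of
semisimple tensor categories}, preprint \texttt{arXiv:2607.19560}.

\bibitem[GN]{GN} C. Galindo, S. Natale, \emph{Simple Hopf algebras and deformations of finite
groups}, Math. Res. Lett. \textbf{14}, 943--954 (2007).

\bibitem[Ge]{Ge} S. Gelaki, \emph{Exact factorizations and extensions of fusion categories},
J. Algebra \textbf{480}, 505--518 (2017).

\bibitem[Ka]{Ka} L. Kadison, \emph{Hopf subalgebras and tensor powers of generalized
permutation modules}, J. Pure Appl. Algebra \textbf{218}, 367--380 (2014).

\bibitem[KO]{KO} A. Kirillov, Jr., V. Ostrik, \emph{On a $q$-analogue of the McKay
correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field
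theories}, Adv. Math. \textbf{171}, 183--227 (2002).

\bibitem[KM]{KM} T. Kobayashi, A. Masuoka, \emph{A result extended from groups to Hopf
algebras}, Tsukuba J. Math. \textbf{21}, 55--58 (1997).

\bibitem[Lo]{Lo} J. H. Loxton, \emph{On the maximum modulus of cyclotomic integers}, Acta
Arith. \textbf{22}, 69--85 (1972).

\bibitem[Mo]{Mo} S. Montgomery, \emph{Hopf algebras and their actions on rings}, CBMS Reg.
Conf. Ser. Math. \textbf{82}, Amer. Math. Soc., Providence, RI, 1993.

\bibitem[MPP]{MPP} M. M\"uller, H. M. Pe\~na Pollastri, J. Plavnik, \emph{On bicrossed product
of fusion categories and exact factorizations}, \texttt{arXiv:2405.10207}.

\bibitem[N1]{N1} S. Natale, \emph{Crossed actions of matched pairs of groups on tensor
categories}, Tohoku Math. J. \textbf{68}, 377--405 (2016).

\bibitem[N2]{N2} S. Natale, \emph{On the notion of exact sequence: from Hopf algebras to tensor
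categories}, \texttt{arXiv:2003.12420}.

\bibitem[Os]{Os} V. Ostrik, \emph{On formal codegrees of fusion categories}, Math. Res. Lett.
\textbf{16}, 895--901 (2009).

\bibitem[Ra]{Ra} D. E. Radford, \emph{The group of automorphisms of a semisimple Hopf algebra
over a field of characteristic $0$ is finite}, Amer. J. Math. \textbf{112}, 331--357 (1990).

\bibitem[St]{St} D. \c{S}tefan, \emph{The set of types of $n$-dimensional semisimple and
cosemisimple Hopf algebras is finite}, J. Algebra \textbf{193}, 571--580 (1997).

\end{thebibliography}

\end{document}
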